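# Pointwise rates and limit laws for multivariate convex regression and log-concave density estimation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the convex least squares estimator and the log-concave maximum likelihood estimator on $\mathbb R^d$ at points where the true Hessian is positive definite. For $d\le3$ both attain the pointwise rate $n^{-2/(d+4)}$, as Seregin and Wellner conjectured for the second estimator. For $d=2$ we find the limit distribution of the estimators, their gradients and their modes at every such point. The limit is a universal stationary field determined by a variational problem driven by white noise. For $d=3$ we prove the same limit law outside a vanishing fraction of points. We also obtain the exact constant in the interior squared error for $d\le 3$, and interior sup-norm rates in all dimensions.

## 1. Introduction

We treat two models together.

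**(R) Convex regression.** We observe $Y_i=f(X_i)+\sigma\varepsilon_i$, $i\le n$, with $\sigma>0$. The $X_i$ are i.i.d. with a density $p$ that is positive on a closed convex set and zero outside it. On that set $f$ is finite and convex, and $Ef(X_1)^2<\infty$. The $\varepsilon_i$ are i.i.d., sub-exponential and independent of the design, with mean 0 and variance 1. The estimator $\hat f_n$ minimizes the sum of squares over all convex functions. As in [21], we take the largest minimizer.

**(D) Log-concave density estimation.** The $X_i$ are i.i.d. with density $p=e^{-f}$, where $f$ is convex. The log-concave maximum likelihood estimator (MLE) [5] is $\hat p_n=e^{-\hat f_n}$. Here we put $\sigma=1$.

In both models $\hat f_n$ is finite exactly on the convex hull of the $X_i$. We write $\nabla\hat f_n$ for any subgradient. A point is **regular** if, on a neighbourhood of it, $p$ is positive and continuous and $f$ is $C^2$ with positive definite Hessian $H$.

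### Previous results

For $d=1$ the pointwise rate is due to Mammen [19]. The limit law is due to Groeneboom, Jongbloed and Wellner [13] in (R), and to Balabdaoui, Rufibach and Wellner [2] in (D). Sup-norm rates are in [9, 10].

For $d\ge2$ the estimators are consistent [4, 21, 22]. Guntuboyina and Sen [14] extended Bronshtein's covering bound [3] with the aim of finding their rates of convergence. This programme, continued in [12], has produced nearly sharp rates in *integrated* loss [15, 16, 17, 18].

Those results do not determine the local behaviour. Even an $L^2$ error of the optimal order $n^{-2/(d+4)}$ yields, by interpolation, only $n^{-8/(d+4)^2}$ at a point. In the plane this is $n^{-2/9}$ instead of $n^{-1/3}$.

Seregin and Wellner [22, §2] proved the pointwise minimax lower bound $n^{-2/(d+4)}$ in (D). They conjectured that the MLE attains it for $d=2,3$, attains it up to logarithms for $d=4$, and has rate $n^{-1/d}$ for $d>4$. The multivariate limit theory is posed as an open problem in [7, 8]. Peng's recent sup-norm theory [20] covers multivariate Lipschitz regression, but the results it cites for convex regression are univariate. To my knowledge, neither the optimal pointwise rate nor a pointwise limit law was known for either estimator in any dimension $d\ge2$.

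### New results

**Theorem 1 (rates).** In both models the following hold.

(a) If $d\le3$ and $x_0$ is regular, then
$$(\hat f_n-f)(x_0)=O_P(n^{-2/(d+4)}),\qquad (\nabla\hat f_n-\nabla f)(x_0)=O_P(n^{-1/(d+4)}).$$

(b) If $A$ is a compact set of regular points, then $\sup_A|\hat f_n-f|=O_P(a_n)$ and $\sup_A|\nabla\hat f_n-\nabla f|=O_P(\sqrt{a_n})$, where
$$a_n=\begin{cases}(\log n/n)^{2/(d+4)},&d\le3,\\ n^{-1/4}(\log n)^{1/2},&d=4,\\ n^{-1/d},&d\ge5.\end{cases}$$

To describe the limit, let $d\le3$, let $W$ be white noise on $\mathbb R^d$, and put
$$\mathcal K=\{v:\mathbb R^d\to\mathbb R\ :\ v(t)+|t|^2/2\text{ is convex}\}.$$
By Bronshtein's bound and Dudley's theorem, $W(\theta v)$ can be defined simultaneously for all $\theta\in C_c^\infty$ and $v\in\mathcal K$. A **competitor** is a random $V\in\mathcal K$ such that $(W,V)$ is jointly stationary and $EV(0)^2<\infty$. Its least squares energy per unit volume is
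$$\mathcal E(V)=\tfrac12EV(0)^2-E\,W(\theta V),\qquad \textstyle\int\theta=1.$$
By stationarity this does not depend on $\theta$.

**Theorem 2 (the limit field).** For $d\le3$ there is a competitor $U$, which is a translation-equivariant measurable function of $W$, such that every competitor $V$ satisfies
$$\mathcal E(V)\ge\mathcal E(U)+\tfrac12E(V(0)-U(0))^2 .$$
In particular, $U$ is the unique minimizer. The variable $U(0)$ has mean zero, positive variance and finite moments of all orders.

For regular $x$ define
$$h_n(x)=\Big(\frac{\sigma^2\sqrt{\det H(x)}}{n\,p(x)}\Big)^{1/(d+4)},\qquad u_{n,x}(t)=\frac{(\hat f_n-f)\big(x+h_n(x)H(x)^{-1/2}t\big)}{h_n(x)^2},$$
with $u_{n,x}=0$ where $\hat f_n=\infty$. Convergence in law, written $\Rightarrow$, and the bounded Lipschitz distance $d_{BL}$ between laws refer to the metric $\sum_k2^{-k}\min(1,\sup_{|t|\le k}|u-v|)$.

**Theorem 3 (limit law in the plane).** Let $d=2$. In both models, $u_{n,x_0}\Rightarrow U$ at every regular point $x_0$. In particular,
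$$n^{1/3}(\hat f_n-f)(x_0)\Rightarrow\Big(\frac{\sigma^2\sqrt{\det H(x_0)}}{p(x_0)}\Big)^{1/3}U(0).$$
With $h=h_n(x_0)$ and $H=H(x_0)$, we also have
$$h^{-1}H^{-1/2}(\nabla\hat f_n-\nabla f)(x_0)\Rightarrow\nabla U(0).$$
If $x_0$ minimizes $f$ and $\hat x_n$ minimizes $\hat f_n$, then
$$h^{-1}H^{1/2}(\hat x_n-x_0)\Rightarrow\operatorname*{argmin}_t\{|t|^2/2+U(t)\}.$$

**Theorem 4 (typical points and exact error).** Let $d\le3$ and put $\delta_n(x)=d_{BL}(u_{n,x},U)$. In both models the following hold.

(a) If $x_0$ is regular, $r_n\to0$ and $r_nn^{1/(d+4)}\to\infty$, then the average of $\delta_n$ over $B(x_0,r_n)$ tends to 0.

(b) If $A$ is a compact set of regular points, then $\int_A\delta_n\to0$ and
$$n^{4/(d+4)}\int_A(\hat f_n-f)^2\ \xrightarrow{\ P\ }\ EU(0)^2\int_A\Big(\frac{\sigma^2\sqrt{\det H}}{p}\Big)^{4/(d+4)}.$$

For $d=3$ I do not prove the limit law at an arbitrary prescribed point. For $d\ge4$ I do not claim that Theorem 1(b) is sharp.

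**Method.** Local perturbations of the estimator go back to [9, 13]. Here we interpolate between the estimator and the truth with a polynomially decaying weight, which gives a Caccioppoli-type inequality (Section 3). A comparison of volume and surface terms then identifies the limit at typical points (Section 4).

To show that no point of the plane is exceptional, we deform the sample in two opposite directions (Section 5). This idea comes from Mermin–Wagner arguments, as in [11]; see [6] for related arguments about ground states in random media. Such deformations destroy convexity, and the main task is to repair it cheaply.

## 2. Preliminaries

Write $B_r=B(0,r)$ and $Q_z=z+[0,1)^d$ for $z\in\mathbb Z^d$. Hessian inequalities are meant in the sense of distributions. The constants $c,C$ do not depend on $n$.

### Rescaling

Fix a regular point $x_0$ and put $H=H(x_0)$. We take $h=\sqrt{a_n}$ for Theorem 1(b), and $h=h_n(x_0)$ with $d\le3$ for everything else. Let $x(t)=x_0+hH^{-1/2}t$, write $X_i=x(t_i)$, and let $D_n$ be the convex hull of the $t_i$. Define
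$$q_n=h^{-2}f\circ x,\quad F_n=h^{-2}\hat f_n\circ x,\quad u_n=F_n-q_n,$$
$$\rho_n=\frac{p\circ x}{p(x_0)},\qquad N=\frac{np(x_0)h^d}{\sqrt{\det H}}.$$
The measure $\sum\delta_{t_i}$ has mean $N\rho_n\,dt$, and $N$ grows at least like a power of $n$. Put
$$\text{(R):}\quad \nu_n=\frac1N\sum\delta_{t_i},\quad Z_n=\frac{\sigma}{Nh^2}\sum\varepsilon_i\delta_{t_i},\quad\psi(u)=\frac{u^2}2;$$
$$\text{(D):}\quad \nu_n=\rho_n\,dt,\quad Z_n=\frac{N\rho_n\,dt-\sum\delta_{t_i}}{Nh^2},\quad\psi(u)=\frac{e^{-h^2u}-1+h^2u}{h^4}.$$

In (D), $\hat f_n$ minimizes $\sum g(X_i)+n\int e^{-g}$ over convex $g$. Hence, in both models, $u_n$ minimizes
$$\mathcal L_n(u)=\int_{D_n}\psi(u)\,d\nu_n-\int_{D_n}u\,dZ_n$$
over all $u:D_n\to\mathbb R$ with $q_n+u$ convex.

Define the residual measure $\mu_n=1_{D_n}(\psi'(u_n)\nu_n-Z_n)$. Convex functions form a cone, so the first-order conditions are
$$\mu_n(G)\ge0\ \text{ for every convex }G:D_n\to\mathbb R,\qquad\mu_n(F_n)=0.\tag{1}$$

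For bounded $b\ge0$ with compact support in the interior of $D_n$, define
$$M_n(b)=\inf\{\mu_n(G):G\text{ convex on }D_n,\ D^2G\succeq bI\}.$$
This functional is monotone, subadditive and positively homogeneous. It measures the cost of repairing a defect of convexity. Indeed, suppose $g$ is continuous in the interior of $D_n$ and agrees with a convex function outside a compact subset of the interior. Applying (1) to $g+G$ gives
$$D^2g\succeq-bI\quad\Longrightarrow\quad-\mu_n(g)\le M_n(b).\tag{2}$$

### Semiconvex functions

**Lemma 5.** Suppose $D^2u\succeq-2I$ on $B(x,3r)$. Suppose a measure $\nu$ gives mass at least $cr^d$ to each ball of radius $r/10$ inside $B(x,3r)$. Then
$$\sup_{B(x,2r)}(|u|+r|\nabla u|)\le Cr^2+C\Big(r^{-d}\int_{B(x,3r)}u^2\,d\nu\Big)^{1/2}.$$

*Proof.* Scale to $r=1$ and $x=0$. The function $g=u+|\cdot|^2$ is convex. Each small ball contains a point where $|g|\le A:=9+(c^{-1}\int u^2d\nu)^{1/2}$. The convex hull of these points contains $B_{5/2}$, so $g\le A$ there. One of the points lies in $B_{1/10}$, so convexity gives $g\ge-5A$ on $B_{5/2}$. Hence $g$ is $CA$-Lipschitz on $B_2$. ∎

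We write $m_z(u)=1+\sup_{B(z,2\sqrt d)}(|u|+|\nabla u|)$.

### A good event

Let $L=r_0/h$, where the constant $r_0$ is so small that $\frac12I\preceq D^2q_n\preceq2I$ and $\frac12\le\rho_n\le2$ on $B_{6L}$. There are numbers $\gamma_n\to0$ and events $E_n$, with $P(E_n)\to1$, on which:

- **(E1)** $B_{6L}\subset D_n$ and $|u_n|\le\gamma_nL^2$ on $B_{6L}$.
- **(E2)** $\nu_n(B(t,\sqrt d/10))\ge c$ for every $t\in B_{5L}$.
- **(E3)** The positive part of the measure $-u_n\mu_n$ has mass at most $CL^{d+4}$.

Property (E1) is uniform consistency on interior compact sets; see [21, Theorem 3.1] and [22, §2.3]. For large $n$ it implies $u_n\psi'(u_n)\ge u_n^2/2$ on $B_{6L}$. Property (E2) is trivial in (D). In (R) it follows from Chernoff's inequality and a union bound.

For (E3), note that $n/(Nh^4)\asymp L^{d+4}$. In (R), completing the square bounds the mass by $\sigma^2\sum\varepsilon_i^2/(4Nh^4)$. In (D), in the original coordinates and on the convex hull,
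$$-u_n\mu_n=\frac1{Nh^4}\Big(\sum_i\log\frac{\hat p_n}{p}(X_i)\,\delta_{X_i}+n\hat p_n\log\frac p{\hat p_n}\,dx\Big).$$
Now use $\hat p_n\log(p/\hat p_n)\le p$, $E|f(X_1)|<\infty$ and $\sup\hat p_n\le C$. The last bound holds because $\hat p_n\ge c$ on a fixed ball by (E1). Log-concavity then gives $\hat p_n\ge(c\sup\hat p_n)^{1/2}$ on a ball of half the radius.

### The noise

Bronshtein [3] proved that uniformly bounded, uniformly Lipschitz convex functions on a cube have sup-norm metric entropy $O(s^{-d/2})$ at radius $s$; see also [14, Theorem III.2]. A function bounded in $C^2$ is a difference of two such functions. So the same entropy bound holds after multiplying by functions from a bounded subset of $C^2$.

Put $\tau=\sigma/(h^2\sqrt N)$. Consider a class of functions with this entropy, bounded by $\eta\le1$ and supported in a given subset of $B_{6L}$ of bounded volume. Symmetrization and Dudley's chaining bound give
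$$E\sup_\varphi|Z_n(\varphi)|\le C\tau\inf_{0\le\alpha\le\eta}\Big(\alpha\sqrt N+\int_\alpha^\eta s^{-d/4}ds\Big).\tag{3}$$

For $z\in\mathbb Z^d\cap B_{5L}$ let $\xi_z=\sup|Z_n(\theta g1_{Q_z})|$. The supremum is over $\|\theta\|_{C^2(Q_z)}\le1$ and convex $g$ with $|g|,|\nabla g|\le1$ on $Q_z$. By (3), $E\xi_z\le C\tau e_N$, where $e_N$ is $1$, $\log N$ or $N^{1/2-2/d}$ according as $d\le3$, $d=4$ or $d\ge5$.

We apply Adamczak's form of Talagrand's inequality [1, Theorem 4] to $\xi_z/\tau$. The variance term is $O(1)$, and the largest summand has $\psi_1$-norm $O(N^{-1/2}\log n)$. Therefore
$$P\big(\xi_z>C\tau(e_N+s)\big)\le e^{-s^2}+3e^{-s\sqrt N/\log n}\qquad(s>0).\tag{4}$$

## 3. Localization and the proof of Theorem 1

For $y\in\mathbb Z^d\cap B_L$ define
$$\Xi_y=\max_{z\in\mathbb Z^d\cap B_{5L}}\frac{1+\xi_z}{1+|z-y|},\qquad K_y=C_0\,\Xi_y^{d+5},$$
where $C_0$ is a large constant.

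**Proposition 6.** For large $n$, on $E_n$, every such $y$ satisfies
$$m_y(u_n)\le K_y,\qquad M_n(1_{Q_y})\le K_y,\qquad |u_n(t)|\le K_y+\tfrac1{50}|t-y|^2\ \text{ on }B_{4L}.$$

*Proof.* Write $u=u_n$, $m_z=m_z(u)$ and $\Xi=\Xi_y$. Let $\delta\le1/100$ be a small constant depending only on $d$. Call $R\ge1$ *valid* if
$$|u(t)|\le\delta(R+|t-y|)^2\qquad\text{for }|t|\le4L.$$

**Step 1: a convex test function.** Let $R\le L$ be valid and put $s=R+|t-y|$. For $|t|\le3L$, a unit vector $e$ and $r=\sqrt\delta\,s$, the bound $D^2u\succeq-2I$ gives
$$e\cdot\nabla u(t)\le\frac{u(t+re)-u(t)}r+r\le6\sqrt\delta\,s.$$

Fix a smooth $\zeta:\mathbb R^d\to[0,1]$ that equals 1 on $B_2$ and is supported in $B_3$. Set
$$\chi(t)=\zeta(t/L)\Big(1+\frac{|t-y|^2}{R^2}\Big)^{-(d+5)/2}+\kappa,\qquad\kappa=(R/L)^{d+5}.$$
Then $0<\chi\le2$, $|\nabla\chi|\le C\chi/s$ and $|D^2\chi|\le C\chi/s^2$. Let $G=2F_n-\chi u$. If $\delta$ is small, then on $B_{4L}$
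$$\begin{aligned}D^2G&=(2-\chi)D^2F_n+\chi D^2q_n-\nabla\chi\otimes\nabla u-\nabla u\otimes\nabla\chi-uD^2\chi\\&\succeq(\tfrac12-C\sqrt\delta)\chi I\succeq\tfrac14\chi I .\end{aligned}$$
Outside $B_{3L}$ we have $G=(2-\kappa)F_n+\kappa q_n$. Thus $G$ is convex on $D_n$, and (1) gives $0\le\mu_n(G)=-\mu_n(\chi u)$.

**Step 2: an energy inequality.** Let $P$ be the union of the cubes $Q_z$ with $|z|\le4L$. The sums below run over these $z$. Off $P$ we have $\chi=\kappa$ and use (E3). On $Q_z$ we write $u=(u+|\cdot-z|^2)-|\cdot-z|^2$ and use the definition of $\xi_z$. This gives
$$\mu_n(G)+\tfrac12\int_P\chi u^2d\nu_n\le C\sum\chi(z)\xi_zm_z+C\kappa L^{d+4}.$$

For $|z|\le3.5L$ apply Lemma 5 with (E2). For the remaining $z$ use $\chi(z)=\kappa$ and $m_z\le CL^2$. Since $\chi$ varies by a bounded factor over bounded distances,
$$\sum\chi(z)m_z^2\le C\sum\chi(z)+C\int_P\chi u^2d\nu_n+C\kappa L^{d+4}.$$
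Combine the two displays using Young's inequality and $1+\xi_z\le\Xi(1+|z-y|)$. We obtain
$$\mu_n(G)+\sum\chi(z)m_z^2\le C\big(\Xi^2R^{d+2}+R^{d+5}/L\big).\tag{5}$$

**Step 3: the smallest valid radius.** Let $R_*$ be the smallest valid radius. If $R_*>1$, equality holds in the definition at some point $t_*$. Put $R=R_*+|t_*-y|$. Then $R$ is valid and $|u(t_*)|=\delta R^2$. By (E1), $R/L\le(\gamma_n/\delta)^{1/2}\to0$.

Apply Lemma 5 at $t_*$, with Lebesgue measure and $r=\eta R$, where $\eta<1/3$. Since $\chi\ge c$ on $B(y,2R)$, inequality (5) gives
$$\delta R^2\le C\eta^2R^2+C\eta^{-d/2}\big(\Xi R+(R/L)^{1/2}R^2\big).$$
Fix $\eta$ with $C\eta^2\le\delta/2$. For large $n$ it follows that $R\le C\Xi$.

So in all cases $R_*\le\min(C\Xi,L)$. This gives the bound on $|u(t)|$, and Lemma 5 then gives the bound on $m_y$. Finally, the function $G$ for $R=R_*$ satisfies $D^2G\succeq cI$ on $Q_y$, and $\mu_n(G)\le C\Xi^{d+5}$ by (5). This bounds $M_n(1_{Q_y})$. ∎

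*Proof of Theorem 1.* For (a), take $h=h_n(x_0)$, so that $\tau=e_N=1$. By (4) and a union bound,
$$\sup_{n,y}EK_y^k<\infty\quad\text{for every }k.\tag{6}$$
Now apply Proposition 6 with $y=0$.

For (b), take $h^2=a_n$. In each of the three cases, $\tau(e_N+\sqrt{\log n})=O(1)$. There are polynomially many cubes, so (4) gives $\max_yK_y\le C$ with probability tending to 1. Proposition 6 proves (b) on a fixed neighbourhood of $x_0$, and finitely many such neighbourhoods cover $A$. ∎

## 4. The limit field: Theorems 2 and 4

From now on $d\le3$ and $h=h_n(x_0)$.

Let $\mathcal T_m$ be the sup-norm closure of the set of products $\theta g$ in which $\theta$ is supported in $B_m$ with $\|\theta\|_{C^2}\le m$, and $g$ is convex on $B_m$ with $|g|,|\nabla g|\le m$. Each $\mathcal T_m$ is compact. We regard $Z_n$ and $W$ as random elements of the closed set of linear functionals in the Polish space $\prod_mC(\mathcal T_m)$. For $\theta\in C_c^\infty$, the map $(W,v)\mapsto W(\theta v)$ is jointly continuous for $v\in\mathcal K$.

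Let $y_n=o(L)$ be deterministic, and move the origin to $y_n$. Then:

- $Z_n\Rightarrow W$. Lindeberg's theorem gives the finite-dimensional limits, and (3) gives asymptotic equicontinuity.
- $\nu_n$ converges vaguely in probability to Lebesgue measure.
- $D^2q_n\to I$ and $\psi''\to1$, locally uniformly.
- $u_n$ is tight, by Proposition 6 and (6).

We call any subsequential limit $(W,u)$ of the shifted pairs $(Z_n,u_n)$ a **local limit**. It satisfies $u\in\mathcal K$.

For $y\in\mathbb R^d$ and $R\ge1$, put $\chi=\zeta((\cdot-y)/R)$ and define
$$\Delta_{y,R}(W,u)=\sup_{v\in\mathcal K}\Big[W(\chi(v-u))-\int\chi u(v-u)-\frac1R\int_{B(y,10R)}v^2\Big]_+ .$$

**Lemma 7.** There are constants such that every local limit satisfies, for all $t,k,y$ and $R\ge1$,
$$E|u(t)|^k\le C_k,\qquad E\Delta_{y,R}(W,u)\le CR^{d-1}.\tag{7}$$

*Proof.* The moment bounds follow from (6). For the second bound, fix $v\in\mathcal K$ and let $g=F_n+\chi(v-u_n)$. Its Hessian is
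$$(1-\chi)D^2F_n+\chi D^2(q_n+v),$$
plus terms containing derivatives of $\chi$. For large $n$ we have $D^2(q_n+v)\succeq-R^{-1}I$ on the support of $\chi$. So on each lattice cube $Q_z$ meeting this support,
$$D^2g\succeq-CR^{-1}\big(m_z(u_n)+m_z(v)\big)I.$$
By (1), (2), Proposition 6 and Lemma 5, on $E_n$,
$$-\mu_n(\chi(v-u_n))\le\frac CR\sum_zK_z\big(K_z+m_z(v)\big)\le\frac1R\int_{B(y,10R)}v^2+\frac CR\sum_zK_z^2 .$$
The last sum does not depend on $v$ and has mean $O(R^d)$. Pass to the limit for finitely many $v$ by Fatou's lemma. Then exhaust a countable dense subset of $\mathcal K$. ∎

Call a pair $(W,u)$ **admissible** if $W$ is white noise, $u\in\mathcal K$, and (7) holds with these constants. The set of admissible laws is nonempty, convex and invariant under translations. It is tight by Lemma 5, and it is closed because $\Delta_{y,R}$ is lower semicontinuous. Averaging the translates of one such law over large balls and taking a limit therefore produces a stationary admissible pair $(W,U)$.

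Suppose $(W,u)$ and $(W,u')$ are admissible with the same noise. Take $v=u'$ in $\Delta_{y,R}(W,u)$, take $v=u$ in $\Delta_{y,R}(W,u')$, and add. The noise terms cancel, leaving
$$E\int_{B(y,R)}(u-u')^2\le CR^{d-1}.\tag{8}$$

*Proof of Theorem 2.* Let $U'$ be a copy of $U$ that is conditionally independent of $U$ given $W$. The triple $(W,U,U')$ is stationary. Dividing (8) by $R^d$ and letting $R\to\infty$ gives $U=U'$ almost surely. Thus $U$ is a measurable function of $W$. It is equivariant by stationarity, and hence ergodic.

Let $V$ be a competitor. The map $\theta\mapsto EW(\theta V)$ is a distribution, by Lemma 5 and the Cauchy–Schwarz inequality. It is translation invariant, so it is a multiple of $\int\theta$. Take $v=V$ in $\Delta_{0,R}(W,U)$, take expectations, divide by $\int\chi$ and let $R\to\infty$. For $\int\theta=1$ we get
$$EW(\theta(V-U))\le E\,U(0)(V(0)-U(0)).$$
This is the asserted energy inequality. Taking $V=U\pm1$ gives $EU(0)=0$.

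It remains to show that $U\ne0$. Let $\phi$ be a smooth even bump function and let $V=\epsilon\,\phi*\operatorname{sign}(\phi*W)$. Its Hessian is bounded by $C\epsilon$, so it is a competitor for small $\epsilon>0$. A Gaussian computation gives $EW(\theta V)=\epsilon\sqrt{2/\pi}\,\|\phi\|_2$. Hence $\mathcal E(V)<0=\mathcal E(0)$ for small $\epsilon$, and so $U\neq0$. ∎

For any admissible $(W,u)$ we may now take $u'=U(W)$ in (8). The local Lipschitz constants of $u$ and $U$ are bounded in probability, uniformly in the location. A small local $L^2$ distance therefore implies a small local uniform distance, and so
$$\lim_{R\to\infty}\ \sup_{(W,u)\text{ admissible}}\ \frac1{|B_R|}\int_{B_R}d_{BL}\big(u(y+\cdot),U\big)\,dy=0.\tag{9}$$

*Proof of Theorem 4.* (a) Put $\beta_n(y)=d_{BL}(u_n(y+\cdot),U)$ and $\mathcal O_n=\{y:|x(y)-x_0|\le r_n\}$. The axes of the ellipsoid $\mathcal O_n$ tend to infinity and are $o(L)$. Every sequence $y_n\in\mathcal O_n$ has a subsequence that gives a local limit. Hence (9) implies
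$$\lim_{R\to\infty}\limsup_n\sup_{y\in\mathcal O_n}\frac1{|B_R|}\int_{B(y,R)}\beta_n=0.$$
Averaging over $y$ shows that the mean of $\beta_n$ over $\mathcal O_n$ tends to 0. By tightness and the continuity of $H$ and $p$, we have $\delta_n(x(y))-\beta_n(y)\to0$ uniformly on $\mathcal O_n$. This proves (a).

(b) If $k_n$ is the uniform density on a shrinking ball centred at 0, then
$$\|1_A*k_n-1_A\|_1\to0.\tag{10}$$
The first claim follows by integrating (a) over $x_0\in A$.

For the second claim, let $g_n=n^{4/(d+4)}(\hat f_n-f)^2$ and $g=EU(0)^2(\sigma^2\sqrt{\det H}/p)^{4/(d+4)}$. By Proposition 6, (6) and compactness, there are events $E_n^*$ with $P(E_n^*)\to1$ such that $E[g_n(x)^2;E_n^*]\le C$ uniformly on a neighbourhood of $A$.

Let $g_{n,R}(x)$ be the average of $g_n$ over $B(x,Rn^{-1/(d+4)})$. Take local limits at a fixed $x\in A$. Uniform integrability, (8) and the mean ergodic theorem for $U^2$ give
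$$\lim_{R\to\infty}\limsup_nE\big[|g_{n,R}(x)-g(x)|;E_n^*\big]=0.$$
These expectations are uniformly bounded, so the same holds after integrating over $x\in A$. Finally, (10) gives $E[|\int_A(g_{n,R}-g_n)|;E_n^*]\to0$ for each $R$. ∎

## 5. The plane: Theorem 3

In this section $d=2$.

### Repairing convexity near creases

Two uniformly close convex functions can have very different gradients near their creases. The next lemma shows that this difference is still small when measured by $M_n$.

**Lemma 8.** For every $K\ge2$ and $\epsilon>0$ there is $\eta>0$ with the following property. For each fixed $z\in\mathbb Z^2$, outside an event of probability at most $\epsilon+o(1)$, the conditions
$$K_z\le K,\qquad D^2v\succeq-KI,\quad|\nabla v|\le K,\quad|v-u_n|\le\eta\ \text{ on }B(z,2)$$
imply $M_n(|\nabla v-\nabla u_n|1_{Q_z})\le\epsilon$, simultaneously for all $v$.

*Proof.* Constants in this proof may depend on $K$. Move the origin to $z$. Let $F$ be $F_n$ minus the tangent plane of $q_n$ at 0. By (1), $\mu_n$ annihilates affine functions, so $\mu_n(F)=0$. On $E_n$, Proposition 6 gives
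$$|t|^2/5-K\le F(t)\le2|t|^2+K\qquad(|t|\le L).\tag{11}$$
In particular, $F$ is $C$-Lipschitz on $B_{10}$. For small $\beta,r>0$ put
$$\Sigma=\{t\in Q_0:\operatorname{diam}\partial F(\bar B(t,r))>\beta\}.$$

**Step 1: away from $\Sigma$.** Compare the difference quotients of $v$ and $u_n$ over steps of length $r$, in every direction. This gives, almost everywhere on $Q_0\setminus\Sigma$,
$$|\nabla v-\nabla u_n|\le\beta+2Kr+2\eta/r.\tag{12}$$

**Step 2: covering $\Sigma$.** Let $a\in\Sigma$. There are affine functions $\ell,\ell'$ that support $F$ at points $x,x'\in\bar B(a,r)$ and satisfy $|\nabla\ell-\nabla\ell'|>\beta$. The convex function $F-\ell$ is nonnegative and vanishes at $x$. It dominates $\ell'-\ell$, so it is at least $\beta r$ on a fixed fraction of the circle $|t-x|=4r$. On that circle its radial derivative is at least $(F-\ell)/(4r)$.

By the divergence theorem, the Laplacian of $F$ gives mass at least $c\beta r$ to $B(a,6r)$. Its total mass on $B_5$ is at most $C$. Taking a maximal $r$-separated subset of $\Sigma$, we cover $\Sigma$ by at most $C/(\beta r)$ discs $B(a,r)$ with $a\in\Sigma$.

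**Step 3: a section of small area.** Fix such an $a$, with $\ell,\ell'$ as above. Choose $\lambda=Cr\le1$ so that every convex combination $\tilde\ell$ of $\ell$ and $\ell'$ satisfies $0\le F-\tilde\ell<\lambda$ on $B(a,2r)$. For $s\in a+[-r,r]^2$ define the convex function
$$G_s(t)=\max\big\{F(t),\ \tilde\ell(t)+\lambda+\lambda\|t-s\|_1\big\}.$$

In each of the four quadrants with corner $s$, the superlevel sets of $G_s-F$ are convex. The set $\{G_s>F\}$ contains $s$, and by (11) it misses a circle $|t|=\Gamma$, where $\Gamma$ depends only on $K$. It therefore lies in $B_\Gamma$. It follows that $0\le G_s-F\le C\lambda$, and that $G_s=F$ outside
$$S(\tilde\ell)=\{t\in B_\Gamma:F(t)-\tilde\ell(t)\le C\lambda\}.$$

Now consider $\ell_i=\ell+(i/k)(\ell'-\ell)$ for $1\le i\le k$. For $i\ne j$, the set $S(\ell_i)\cap S(\ell_j)$ lies in a strip of width $C\lambda k/\beta$. Hence
$$\sum_i|S(\ell_i)|\le|B_\Gamma|+C\lambda k^3/\beta .$$
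Taking $k=\lceil r^{-1/3}\rceil$, we can choose $\tilde\ell$ with $|S(\tilde\ell)|\le\alpha:=Cr^{1/3}/\beta$.

**Step 4: the cost.** Let $\omega_n(\alpha)$ be the supremum of $|\mu_n(A)|$ over convex sets $A\subset B_\Gamma$ with $|A|\le\alpha$. The layer-cake formula gives
$$\mu_n(G_s)=\mu_n(G_s-F)\le C\lambda\,\omega_n(\alpha).$$
On $B(a,r)$ the second term in the definition of $G_s$ is the larger one. So the average of $G_s$ over $s\in a+[-r,r]^2$ has Hessian $(\lambda/r)I$ there. Therefore $M_n(1_{B(a,r)})\le Cr\,\omega_n(\alpha)$. Summing over the cover and using (12), we get
$$M_n(|\nabla v-\nabla u_n|1_{Q_0})\le K(\beta+2Kr+2\eta/r)+C\beta^{-1}\omega_n(Cr^{1/3}/\beta).\tag{13}$$

The convex subsets of a planar disc have $L^2$ bracketing entropy $O(1/s)$ at radius $s$ [23, Corollary 2.7.9]. On this class $\nu_n$ therefore converges uniformly in probability to Lebesgue measure. By the bracketing central limit theorem [23, Theorem 2.11.9], $Z_n$ converges on this class to white noise, whose paths are uniformly $L^2$-continuous.

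Since $|u_n|\le C$ on $B_\Gamma$, it follows that $\omega_n(\alpha)1_{\{K_z\le K\}}\to0$ in probability as $n\to\infty$ and then $\alpha\to0$. The limiting bounds do not depend on $z$. In (13), choose first $\beta$, then $r$, and then $\eta$. ∎

### Translation invariance

**Proposition 9.** If $u$ is a subsequential limit in law of $u_n$, then $u(y+\cdot)$ has the same law as $u$ for every $y\in\mathbb R^2$.

*Proof.* Fix $y$, an integer $J\ge1$ and $0<\epsilon<1/2$. The radius $R$ below will be large depending on these. The constants $C$ may depend on $y$, but not on $J$, $\epsilon$ or $R$. We let $n\to\infty$ with all these parameters fixed.

**Step 1: two opposite deformations.** Choose a smooth divergence-free vector field $w$ that equals $y$ on $B_1$ and vanishes outside $B_2$. One obtains it by cutting off a linear stream function. Put $R_j=4^jR$ and $A_j=\{R_j/2\le|t|\le2R_j\}$ for $1\le j\le J$. Let $\Phi_j^\pm$ be the flow of $w(\cdot/R_j)$ at time $\pm1/J$, and set
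$$T_\pm=\Phi_J^\pm\circ\cdots\circ\Phi_1^\pm .$$

These maps preserve area and move points by at most $C$. They equal $t\pm y$ on $B_{2R}$, and they equal the identity outside $B_{2R_J}$. On $A_j$ we have $T_\pm=\Phi_j^\pm\pm(J-j)y/J$. Expanding the flow in time gives, on $A_j$,
$$\begin{aligned}DT_\pm&=I\pm\frac{Dw(t/R_j)}{JR_j}+O\Big(\frac1{J^2R_j^2}\Big),\\ D^2T_\pm&=\pm\frac{D^2w(t/R_j)}{JR_j^2}+O\Big(\frac1{J^2R_j^3}\Big).\end{aligned}\tag{14}$$

**Step 2: three samples with the same law.** Let $Q$ be a closed square centred at 0 that contains $B_{3R_J}$. Let $\Psi_n:Q\to Q$ be the Knothe–Rosenblatt map that sends the normalized measure $\rho_n\,dt$ to the uniform law. Since $\rho_n\to1$ uniformly on $Q$, both $\Psi_n$ and its inverse tend uniformly to the identity.

Let $S_\pm=\Psi_n^{-1}T_\pm\Psi_n$ on $Q$, extended by the identity. Then $S_\pm$ preserves $\rho_n\,dt$, and $S_\pm-T_\pm\to0$ uniformly.

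Form two new samples with points $S_\pm(t_i)$. In (R), generate their responses from $f$ using the same errors $\varepsilon_i$. Each new sample has exactly the law of the original one. We mark the associated objects with a superscript $\pm$.

The event $\{2Q\subset D_n\}$ is the same for all three samples. On it the three convex hulls coincide, and
$$\mathcal L_n^\pm(u)=\mathcal L_n(u\circ S_\pm)\quad\text{for every }u.\tag{15}$$

Put $v^\pm=u_n^\pm\circ T_\pm$. Functions $u$ with $|u|\le\Lambda$ and $D^2u\succeq-2I$ on $2Q$ are uniformly Lipschitz on $Q$. For fixed $\Lambda$, the differences $u\circ S_\pm-u\circ T_\pm$ therefore tend uniformly to 0, and they satisfy the entropy bound required for (3). Since $u_n^\pm$ is tight, (3) and (15) give
$$\mathcal L_n(v^\pm)=\mathcal L_n^\pm(u_n^\pm)+o_P(1).$$
The convexity of $\psi$, together with $\psi''\to1$ and the convergence of $\nu_n$ on $Q$, gives
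$$\mathcal L_n(v^\pm)\ge\mathcal L_n(u_n)+\mu_n(v^\pm-u_n)+\tfrac12\int_Q(v^\pm-u_n)^2-o_P(1).$$

Define
$$I_n=\sum_\pm\int_Q(v^\pm-u_n)^2,\qquad\Theta_n=\sum_\pm\big(\mathcal L_n^\pm(u_n^\pm)-\mathcal L_n(u_n)\big),$$
and let $g=2q_n+v^++v^-$. Adding the two inequalities and using $\mu_n(F_n)=0$, we obtain
$$\tfrac12I_n\le\Theta_n-\mu_n(g)+o_P(1).\tag{16}$$

**Step 3: the defect of convexity.** Outside $B_{2R_J}$, $g$ equals the convex function $F_n^++F_n^-$. On $Q$ the chain rule gives
$$D^2v^\pm\succeq-DT_\pm^{\mathsf T}\,(D^2q_n\circ T_\pm)\,DT_\pm+\sum_k(\partial_ku_n^\pm\circ T_\pm)\,D^2T_\pm^k .$$
We add these two inequalities and use (14). The first-order terms from $DT_\pm$ cancel. Those from $D^2T_\pm$ leave only a difference of gradients. Thus $D^2g\succeq-bI$, where
$$b=o(1)1_Q+C\sum_{j=1}^J\frac{1_{A_j}}{R_j^2}\Big(\frac{1+|\nabla v^+|+|\nabla v^-|}{J^2}+\frac1J\sum_\pm|\nabla v^\pm-\nabla u_n|\Big).$$

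We work on $E_n\cap E_n^+\cap E_n^-$. Let
$$\bar K_z=C\sum_{|z'-z|\le C}(K_{z'}+K_{z'}^++K_{z'}^-).$$
Its moments are bounded independently of $z,J,R,n$. On $B(z,3)$ it bounds $|\nabla u_n|$ and $|\nabla v^\pm|$, and $D^2v^\pm\succeq-\bar K_zI$ there.

Apply Lemma 8 with $K=1/\epsilon$. Call $z$ *bad* if $\bar K_z>K$ or if the exceptional event of the lemma occurs at $z$. This has probability at most $C\epsilon+o(1)$. We claim that
$$M_n(|\nabla v^\pm-\nabla u_n|1_{Q_z})\le\epsilon+2\bar K_z^2\,1_{\{z\text{ bad}\}}+C_\epsilon\int_{B(z,3)}(v^\pm-u_n)^2 .$$
The left side is always at most $2\bar K_z^2$, which settles the case of bad $z$. If $z$ is not bad and $|v^\pm-u_n|\le\eta$ on $B(z,2)$, then Lemma 8 applies. In the remaining case, the Lipschitz bounds force the integral to exceed a positive constant depending only on $K$ and $\eta$. This proves the claim.

Each $A_j$ meets $O(R_j^2)$ unit squares. Summing over them and using (2), we get
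$$-\mu_n(g)\le\Pi_n+CC_\epsilon R^{-2}I_n+o_P(1),$$
where
$$\Pi_n=C\sum_{j=1}^J\frac1{R_j^2}\sum_{z:\,Q_z\cap A_j\neq\emptyset}\Big(\frac{\bar K_z^2}{J^2}+\frac{\epsilon+\bar K_z^21_{\{z\text{ bad}\}}}J\Big).$$
By the Cauchy–Schwarz inequality, $\limsup_nE\Pi_n\le C(J^{-1}+\sqrt\epsilon)$. For large $R$, inequality (16) becomes
$$\tfrac14I_n\le\Theta_n+\Pi_n+o_P(1).\tag{17}$$

**Step 4: $\Theta_n$ contributes nothing on average.** The three minimum values have the same law, but they need not be integrable, so we truncate. For $\Lambda\ge1$, let $\mathcal L_{n,\Lambda}$ be the infimum of $\mathcal L_n$ over feasible $u$ with $|u|\le\Lambda$ on $2Q$. Set it to 0 if $2Q\not\subset D_n$. Define $\mathcal L_{n,\Lambda}^\pm$ in the same way. These three variables are finite and identically distributed.

By (15), $|\mathcal L^\pm_{n,\Lambda}-\mathcal L_{n,\Lambda}|$ is at most the supremum of $|\mathcal L_n(u\circ S_\pm)-\mathcal L_n(u)|$ over this class. Only $Q$ contributes to this difference. By (4), applied to each sample, the supremum has $L^2$ norm at most $C_Q\Lambda^2$ for large $n$.

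Two identically distributed variables with an integrable difference have mean difference zero: truncate both and use dominated convergence. Hence
$$\Theta_{n,\Lambda}=\sum_\pm(\mathcal L^\pm_{n,\Lambda}-\mathcal L_{n,\Lambda})$$
satisfies $E\Theta_{n,\Lambda}=0$ and $\|\Theta_{n,\Lambda}\|_2\le C_Q\Lambda^2$.

Let $\mathcal G$ be the event on which $E_n\cap E_n^+\cap E_n^-$ holds, $\Theta_n=\Theta_{n,\Lambda}$, and the $o_P(1)$ term in (17) is at most $\epsilon$. Proposition 6 and (6) give $P(\mathcal G^c)\le C_Q\Lambda^{-6}+o(1)$. Since $E[\Theta_{n,\Lambda};\mathcal G]=-E[\Theta_{n,\Lambda};\mathcal G^c]$, we obtain
$$E\min(1,I_n/4)\le C_Q\Lambda^2P(\mathcal G^c)^{1/2}+E\Pi_n+\epsilon+P(\mathcal G^c).$$
Letting $n\to\infty$ and then $\Lambda\to\infty$ gives
$$\limsup_nE\min(1,I_n/4)\le C(J^{-1}+\sqrt\epsilon).$$

**Step 5: conclusion.** On $B_{2R}$ we have $v^+=u_n^+(y+\cdot)$, which has the law of $u_n(y+\cdot)$. The right side above can be made arbitrarily small, and $R$ arbitrarily large. So for every ball $B$, the functions $u$ and $u(y+\cdot)$ have the same law in $L^2(B)$. Both are continuous, so their laws agree. ∎

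*Proof of Theorem 3.* By Proposition 9, every subsequential limit $u$ of $u_n$ has a stationary law. The integrand in (9) is then constant in $y$, so $d_{BL}(u,U)=0$. Hence $u_n\Rightarrow U$.

The field $U$ is stationary and differentiable almost everywhere, so it is almost surely differentiable at 0. Subgradients of converging convex functions converge at any point where the limit is differentiable. This gives the statement about gradients.

Finally, let $F=|\cdot|^2/2+U$. The moment bounds, Lemma 5 and the Borel–Cantelli lemma give $U(t)=o(|t|)$ almost surely. So the convex conjugate $F^*$ is finite, and it is differentiable almost everywhere. The field $F^*-|\cdot|^2/2$ is stationary, so $F^*$ is almost surely differentiable at 0. Thus $F$ almost surely has a unique minimizer.

If $\nabla f(x_0)=0$, then $F_n-q_n(0)\Rightarrow F$. Minimizers of convex functions converge when the functions converge locally uniformly to a limit with a unique minimizer. This proves the last statement. ∎
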